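\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\tc}{\tilde{c}}
\newcommand{\eps}{\epsilon}
\newcommand{\hchi}{\widehat{\chi}}
\newcommand{\vp}{\varpi}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Form factors of the minimal ADE theories]{Form factors of the minimal ADE theories:\\ classification and counting by conformal characters}
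\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the form factor equations of the minimal scattering theories of type ADE, for any number of particles and in every sector of charge and semilocality. All solutions come from equivariant Euler characteristics of Nakajima quiver varieties at a root of unity. Filtering them by growth and counting them by spin, we recover the operator content of the coset conformal field theory $\widehat{\fg}_1\oplus\widehat{\fg}_1/\widehat{\fg}_2$, as predicted by Cardy--Mussardo and Koubek. In types $A_n,D_n,E_6,E_7$, we also prove that the chiral solutions are counted by the fermionic sums of Kedem--Klassen--McCoy--Melzer.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}

A massive integrable field theory in two dimensions can be described from either end. In the infrared, one specifies particles and their $S$-matrix. A local operator is then encoded by its \emph{form factors}, an infinite family of meromorphic functions subject to linear equations that involve only the $S$-matrix \cite{KW,Sm}. In the ultraviolet, the theory is a perturbed conformal field theory, whose operators are organized by the chiral algebra. Cardy and Mussardo \cite{CM} proposed that both descriptions give the same list,
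\begin{equation}\label{eq:CM}
 \{\text{solutions of the form factor equations}\}\ \simeq\ \{\text{operators of the conformal theory}\},
\end{equation}
and tested this for the thermal Ising model.

\medskip\noindent
The usual approach to \eqref{eq:CM} counts the \emph{kernel solutions}, those with vanishing residues. It was carried out for perturbations of the minimal models $M_{2,2n+3}$ and $M_{3,5}$ in \cite{Chr,Ko1}, applied to the Ising model in a magnetic field in \cite{Ko2}, and refined for the Lee--Yang model in \cite{DN}. For the restricted sine-Gordon model, see \cite{JMT}. Koubek \cite{Ko1} gave \eqref{eq:CM} a precise form by filtering the solutions according to their growth. To turn such a count into a proof, one must show that every kernel solution extends to all particle numbers with the prescribed growth.

\medskip\noindent
The \emph{minimal ADE theories} \cite{BCDS,Do,KM} have one particle for each node of the Dynkin diagram of a simply laced Lie algebra $\fg$. Their ultraviolet limits are the cosets $\widehat{\fg}_1\oplus\widehat{\fg}_1/\widehat{\fg}_2$. These are the $\mathbb Z_{n+1}$ parafermions for $A_n$, orbifolds with $c=1$ for $D_n$, and the tricritical Potts, tricritical Ising and Ising models for $E_6,E_7,E_8$. Particular families of form factors are known in type $A$ \cite{BFK} and type $E_8$ \cite{Al}, and form factors with few particles were computed in \cite{DM,AMV}. Oota \cite{Oo} set up the equations for all types and left the higher form factors open. One difficulty is that the $S$-matrices have poles of high order. We know of no proof of \eqref{eq:CM} for this family beyond special cases.

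\medskip\noindent
In this paper we prove \eqref{eq:CM}, in Koubek's form, for all these theories. The solutions fall into sectors labelled by a charge and a semilocality, both in $P/Q$. In each sector they are filtered by spaces $\CF^\sigma_\nu$, where $\sigma$ is the charge and the dominant weight $\nu$ bounds the growth. For large $\nu$, the generating function of their dimensions by spin is
\begin{equation}\label{eq:intro}
 \sum_{\lambda\in P^+\cap\sigma}\frac{t^{(\lambda,\lambda-\nu)}}{(t)_\lambda}
 \ =\ \sum_{\mu} b^{\sigma,\nu-\sigma}_\mu(t)\, b^{[\nu]}_\mu(t^{-1}).
\end{equation}
The first factors on the right are the coset characters, and the second ones are finitized characters that converge to coset characters as $\nu\to\infty$. Outside type $E_8$, we prove the same formula for $\nu=0$. It then counts the chiral operators, and the left side is the fermionic sum of \cite{KKMM}.

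\medskip\noindent
The proof has two halves. First, we extend each kernel solution by taking Euler characteristics of tautological classes on quiver varieties. This is related to the description of form factors by deformed $W$-algebras \cite{Luk,AL}, and of deformed $W$-currents by quiver varieties \cite{Nek,KP}. Second, we show that there are no other solutions. Near a pole, the form factors are specializations of one symmetric function, indexed by Kostant partitions. The restriction method of \cite{AB,FR} then removes the high order poles. The chiral count needs one more step, in the style of \cite{FS}, which extracts forced zeros at the origin.

\medskip\noindent
Our results concern the solutions of the equations. We do not address the convergence of form factor series, nor do we match individual solutions with individual conformal fields.

\subsection{Outline of the paper}

\

\medskip\noindent
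$\bullet$ Section~\ref{sec:pre} sets up the equations and states the main results, Theorems~\ref{thm:class} and~\ref{thm:count}. It ends with the two facts on which they rest, Lemmas~\ref{lem:ext} and~\ref{lem:lead}.

\medskip\noindent
$\bullet$ Section~\ref{sec:exist} constructs solutions from quiver varieties and proves Lemma~\ref{lem:ext}.

\medskip\noindent
$\bullet$ Section~\ref{sec:poles} treats the high order poles and proves Lemma~\ref{lem:lead} and Theorem~\ref{thm:class}.

\medskip\noindent
$\bullet$ Section~\ref{sec:count} counts the solutions of given growth and obtains the left side of \eqref{eq:intro}.

\medskip\noindent
$\bullet$ Appendix~\ref{sec:app} derives the identity \eqref{eq:intro} from results of Cherednik and Cherednik--Feigin.

\section{Preliminaries}\label{sec:pre}

\subsection{Root data and Dynkin quivers}

Let $\fg$ be a simple Lie algebra of type ADE, with set of nodes $I$ (numbered as in Bourbaki), Coxeter number $h$, weight lattice $P$ and root lattice $Q$. We normalize $|\alpha_a|^2=2$, put $\hgt\lambda=(\lambda,\rho)$, and define $\bar a$ by $\vp_{\bar a}=-w_0\vp_a$. The irreducible module of highest weight $\lambda\in P^+$ is denoted by $R(\lambda)$. Set
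\[
 \eps=e^{i\pi/h},\qquad C(q)_{ab}=(q+q^{-1})\delta_{ab}-\delta_{a\sim b},\qquad (C(q)^{-1})_{ab}=\sum_{k\ge1}\tc_{ab}(k)q^k,
\]
and $\tc_{ab}(k)=0$ for $k\le 0$. For $1\le k\le h$, the number $\tc_{ab}(k)$ is the dimension of the space of paths of length $k-1$ from $a$ to $b$ in the preprojective algebra $\Pi$. In particular, $\tc_{ab}(h)=0$ and $\tc_{ab}(h-1)=\delta_{\bar ab}$.

We recall the structure of the derived category of a Dynkin quiver of type $\fg$, see \cite{HL,Fu}. Its indecomposable objects are $X_{a,p}$, where $a\in I$ and $p$ is an integer whose parity is the colour of $a$ in a fixed bipartition of $I$. We have $X_{a,p}[1]=X_{\bar a,p+h}$. The objects with $p$ in an interval of $h$ consecutive integers are the indecomposable representations of a bipartite quiver of type $\fg$. If the \emph{gap} $k=p-r$ satisfies $0\le k<h$, then
\begin{equation}\label{eq:homext}
 \dim\Ext^1(X_{a,p},X_{b,r})=\tc_{ab}(k-1),\qquad \dim\Hom(X_{b,r},X_{a,p})=\tc_{ab}(k+1).
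\end{equation}
The first formula also holds for $k=h$. For $0<k<h$, both groups vanish when their arguments are interchanged.

\begin{Def}
A \textbf{fusing} is a pair $(X_{a,p},X_{b,r})$ with gap $0<k<h$ such that $\tc_{ab}(k-1)=1$ and $\tc_{ab}(k+1)=0$. The middle term of its non-split extension is indecomposable, say $X_{c,s}$, and we write $(a,b)\to c$.
\end{Def}

\subsection{The $S$-matrix and minimal form factors}

The minimal $S$-matrix of type $\fg$ is
\[
 S_{ab}(\theta)=\prod_{k=1}^{h-1}\big(\mathsf s_{k-1}(\theta)\,\mathsf s_{k+1}(\theta)\big)^{\tc_{ab}(k)},\qquad
 \mathsf s_k(\theta)=\frac{\sinh\frac12(\theta+i\pi k/h)}{\sinh\frac12(\theta-i\pi k/h)} .
\]
It satisfies $S_{\bar ab}(i\pi-\theta)=S_{ab}(\theta)$ and $S_{aa}(0)=-1$. For $0<k<h$, its pole at $i\pi k/h$ has order $\tc_{ab}(k-1)+\tc_{ab}(k+1)$. The simple poles in the direct channel are the fusings, and the above description of the bound state is Dorey's rule \cite{Do}.

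The \emph{minimal form factor} \cite{KW,Oo} is the meromorphic function given for $0<\operatorname{Im}\theta<2\pi$ by
\[
 G_{ab}(\theta)=\mathrm{const}\cdot\exp\int_0^\infty\frac{2\cosh(y/h)\,\big(C(e^{y/h})^{-1}\big)_{ab}}{y\sinh y}
 \Big(1-\cos\frac{(\theta-i\pi)y}{\pi}\Big)\,dy .
\]
It has the following standard properties, the last of which fixes the positive constant.
\begin{itemize}
\item[(G1)] $G_{ab}=G_{ba}=G_{\bar a\bar b}$, and $G_{ab}(\theta)=S_{ab}(\theta)G_{ab}(-\theta)=G_{ab}(2\pi i-\theta)$.
\item[(G2)] $G_{ab}$ is holomorphic for $0\le\operatorname{Im}\theta\le2\pi$. Its only zeros there are simple zeros at $0$ and $2\pi i$ when $a=b$. Also, $G_{ab}(iu)>0$ for $0<u<2\pi$.
\item[(G3)] $G_{ab}(\theta)\sim e^{(\vp_a,\vp_b)(\theta-i\pi)}$ as $\operatorname{Re}\theta\to+\infty$ in this strip. Hence, by (G1), we have $|G_{ab}(\theta)|\sim e^{(\vp_a,\vp_b)|\operatorname{Re}\theta|}$ at both ends of any horizontal strip.
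\end{itemize}
We put $g_a=|G'_{aa}(0)|$ and $\varphi_q(z)=q+q^{-1}-z-z^{-1}$. Then
\begin{equation}\label{eq:mesh}
 \frac{G_{ab}(\theta+i\pi/h)\,G_{ab}(\theta-i\pi/h)}{\prod_{d\sim a}G_{db}(\theta)}=\varphi_\eps(e^\theta)^{\delta_{ab}} .
\end{equation}
Indeed, up to a constant, the left side is obtained by multiplying the kernel of the integral by $C(e^{y/h})$. The kernel $1/(y\sinh y)$ produces $\sinh(\theta/2)$, and (G3) determines the constant.

\subsection{The form factor equations}

A \emph{configuration} is a sequence $A=(a_1,\dots,a_n)$ of nodes, possibly empty. Its weight is $w(A)=\sum_j\vp_{a_j}$, and we write $\hgt A=\hgt w(A)$. Each entry carries a rapidity $\theta_j$, and $x_j=e^{\theta_j}$. Fix a \emph{charge} $\sigma\in P/Q$ and a weight $\xi\in P$. Only the class of $\xi$ modulo $Q$ will matter, and it determines the \emph{semilocality} factors $\gamma_a=e^{2\pi i(\vp_a,\xi)}$.

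\begin{Def}
A \textbf{solution} in the sector $(\sigma,\xi)$ is a family of functions $F_A(\theta_1,\dots,\theta_n)$, vanishing unless $w(A)\in\sigma$, with the following properties.

\noindent
{\rm(F1)} We have $F_A=f_A\cdot\prod_{j<l}G_{a_ja_l}(\theta_j-\theta_l)$, where
\[
 f_A=\frac{N_A(x)}{D_A(x)}\prod_je^{(\vp_{a_j},\xi)\theta_j},\qquad
 D_A=\prod_{j\ne l}\prod_{k=2}^h\big(1-\eps^kx_l/x_j\big)^{\tc_{a_ja_l}(k-1)},
\]
and the $N_A$ are Laurent polynomials that are unchanged by permutations of the pairs $(a_j,x_j)$.

\noindent
{\rm(F2)} The pole of $F_{\bar a,a,A}(\theta',\theta,\theta_1,\dots,\theta_n)$ at $\theta'=\theta+i\pi$ is at most simple, with residue
\[
 i\Big(1-\gamma_{\bar a}\prod_lS_{aa_l}(\theta-\theta_l)\Big)F_A .
\]

\noindent
{\rm(F3)} For every fusing $(X_{a,p},X_{b,r})$ with middle term $X_{c,s}$, we have
\[
 \Res_{\theta'=\theta}F_{a,b,A}\Big(\theta'+\tfrac{i\pi(p-s)}h,\ \theta+\tfrac{i\pi(r-s)}h,\ \dots\Big)=i\,\Gamma\,F_{c,A}(\theta,\dots),
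\]
where $\Gamma^2$ is the modulus of the residue of $S_{ab}$ at $i\pi(p-r)/h$, and $\Gamma>0$.

\noindent
A solution has \textbf{spin} $\ell$ if adding $\beta$ to all rapidities multiplies it by $e^{\ell\beta}$.
\end{Def}

Condition (F1) is the usual form of Watson's equations for functions of exponential growth, with the orders of poles prescribed in \cite{DM}. Nothing but the order is imposed at the higher poles.

\subsection{Main results}

For $\lambda=\sum_a\lambda_a\vp_a\in P^+$, let $\Lambda_\lambda$ be the ring of Laurent polynomials in $\lambda_a$ variables of each colour $a$, symmetric in each colour. Its subring of polynomials has Hilbert series $1/(t)_\lambda$, where $(t)_\lambda=\prod_a\prod_{k=1}^{\lambda_a}(1-t^k)$.

\begin{Thm}\label{thm:class}
There are linear maps $\tau\mapsto F^{\lambda,\xi,\tau}$ from $\Lambda_\lambda$ to solutions, such that
$(\tau_\lambda)\mapsto\sum_\lambda F^{\lambda,\xi,\tau_\lambda}$ is a bijection from $\prod_{\lambda\in P^+\cap\sigma}\Lambda_\lambda$ onto the space of all solutions in the sector $(\sigma,\xi)$. The sum is finite on each configuration.
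\end{Thm}

We say that $F_A$ has \emph{order at least $\kappa$ in $\theta_j$} if $F_A=O(e^{\kappa\theta_j})$ as $\operatorname{Re}\theta_j\to-\infty$, the other rapidities being fixed and generic. By (G3), this means that the order of $f_A$ at $x_j=0$ is at least $\kappa+(\vp_{a_j},w(A)-\vp_{a_j})$. For $\nu\in P^+$, put
\[
 \kappa_a(\nu)=\min\big\{(\mu,\mu-\nu)\ \big|\ \mu\text{ is a weight of }R(\vp_a)\big\}.
\]
We call $\nu$ \emph{stable} if $\kappa_a(\nu)=(\vp_a,\vp_a-\nu)$ for all $a$. Every dominant weight is stable in type $A_n$. In any type, $\nu$ is stable once all its coordinates are at least $\max_a|\vp_a|^2$.

\begin{Def}
Let $\CF^\sigma_\nu[\ell]$ be the space of solutions of spin $\ell$ in the sector $(\sigma,\sigma-\nu)$ such that every $F_A$ has order at least $\kappa_{a_j}(\nu)$ in every $\theta_j$.
\end{Def}

Let $\nu\to\infty$ in a class modulo $Q$, meaning that all its coordinates grow. Then $\kappa_a(\nu)\to-\infty$. So these spaces exhaust the solutions whose growth exponent is bounded independently of $A$, a bound that is part of the axioms in \cite{Ko1}. At the other extreme, $\nu=0$ gives the \emph{chiral} solutions.

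We grade all characters by the Sugawara operator $L_0$. Let $\Theta_\sigma$ be the character of the level one integrable $\widehat\fg$-module with weights in $\sigma$, and let $\Theta^{(2)}_\mu$ be the characters of level two. The \emph{coset characters} are defined by
\[
 \Theta_\sigma\Theta_{\sigma'}=\sum_\mu b^{\sigma,\sigma'}_\mu(t)\,\Theta^{(2)}_\mu .
\]
Their finitizations $b^{[\nu]}_\mu(t)$, obtained from Demazure modules, are defined in \eqref{eq:fin} below. They are finite sums of powers of $t$, and $b^{[\nu]}_\mu\to b^{0,\nu}_\mu$ coefficientwise as $\nu\to\infty$.

\begin{Thm}\label{thm:count}
Suppose that $\nu$ is stable, or that $\nu=0$ and $\fg\ne E_8$. Then for every $\sigma\in P/Q$,
\begin{equation}\label{eq:count}
 \sum_\ell\dim\CF^\sigma_\nu[\ell]\ t^\ell
 =\sum_{\lambda\in P^+\cap\sigma}\frac{t^{(\lambda,\lambda-\nu)}}{(t)_\lambda}
 =\sum_\mu b^{\sigma,\nu-\sigma}_\mu(t)\,b^{[\nu]}_\mu(t^{-1}).
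\end{equation}
For $\nu=0$, the right side is $b_0^{\sigma,-\sigma}(t)$.
\end{Thm}

\begin{Rk}
Write $\bar t$ for $t^{-1}$ in the last factor and let $\nu\to\infty$. The sector $(\sigma,\xi)$ then gives
\[
 \sum_\mu b^{\sigma,-\xi}_\mu(t)\,b^{0,\sigma-\xi}_\mu(\bar t).
\]
The sum over $\sigma$ for $\xi=0$ is the diagonal partition function of the coset theory. The sectors with $\xi\ne0$ give the disorder and parafermionic operators. For $\fg=A_1$, this is the count of \cite[\S2]{Ko1}. For $\fg=E_7$ and $\nu=0$, the two charges give the characters of weights $0$ and $3/2$ of the tricritical Ising model.
\end{Rk}

\subsection{Two key lemmas}

The first lemma says that every kernel solution extends, with controlled growth.

\begin{Lem}\label{lem:ext}
For $\lambda\in P^+$, $\xi\in P$ and $\tau\in\Lambda_\lambda$, there is a solution $F^{\lambda,\xi,\tau}$, linear in $\tau$, such that:

\noindent
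{\rm(a)} it vanishes on $A$ unless $w(A)-\lambda$ is a sum of simple roots (possibly empty);

\noindent
{\rm(b)} for $w(A)=\lambda$, we have $f_A=\tau(x)\prod_jg_{a_j}^{1/2}e^{(\vp_{a_j},\xi)\theta_j}$;

\noindent
{\rm(c)} if $\xi=\lambda-\nu$ and $\tau$ is a homogeneous polynomial, then it lies in $\CF^{\lambda}_\nu[(\lambda,\lambda-\nu)+\deg\tau]$.
\end{Lem}

The second lemma says that every solution begins with a kernel solution.

\begin{Lem}\label{lem:lead}
If a solution satisfies $F_B=0$ for all $B$ with $\hgt B<\hgt A$, then $D_A$ divides $N_A$.
\end{Lem}

\section{Solutions from quiver varieties}\label{sec:exist}

This section proves Lemma~\ref{lem:ext}. We compute residues with $q$ as a variable, and set $q=\eps$ afterwards.

\subsection{The construction}

We refer to \cite{Na} for quiver varieties. Let $\widetilde\Pi$ be the path algebra of the doubled framed Dynkin quiver, modulo the preprojective relations at the unframed vertices. We write a module as $V\oplus W$, where $W$ is the framing part. It is \emph{stable} if no nonzero submodule lies in $V$.

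Given $A$, let $W$ have one basis vector at the node $a_j$ for each $j$. Let $\fM=\fM(\lambda,A)$ be the moduli space of stable modules with $\sum_a\dim V_a\cdot\alpha_a=w(A)-\lambda$. It is smooth of dimension $|w(A)|^2-|\lambda|^2$, and it is empty unless $\lambda$ is a weight of $R(w(A))$. A torus $T$ with coordinates $x_1,\dots,x_n,q$ acts on $\fM$. Here $x_j$ is the character of the $j$-th basis vector and $q$ is the weight of each arrow. In terms of the tautological bundles $\CV=(\CV_a)$, put
\begin{equation}\label{eq:Xi}
 \CC=W-C(q)\CV,\qquad
 \Xi=\CV^*W+W^*\CV-\CV^*C(q)\CV=W^*C(q)^{-1}W-\CC^*C(q)^{-1}\CC .
\end{equation}
The class of the cotangent bundle is $q\,\Xi$.

Consider the paths from framing to framing whose inner part runs through a homogeneous basis of $\Pi$. Their matrix entries define an equivariant map $\pi\colon\fM\to\BE$ to a vector space. The coordinates on $\BE$ have weights $q^kx_l/x_j$ with multiplicities $\tc_{a_ja_l}(k-1)$, for $2\le k\le h$ and all $j,l$. The map $\pi$ is proper \cite{Lus}. If $e$ denotes the framing idempotent, then $\pi$ records $W$ as a module over $e\widetilde\Pi e$.

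Express $\tau$ as a polynomial in the power sums of nonzero degree of each colour. We choose this expression linearly in $\tau$, preserving degrees, and using only positive degrees when $\tau$ is a polynomial. Substituting the Adams operations of $\CC$ for the power sums gives a class $\tau(\CC)$. Put
\[
 \CE=\tau(\CC)\cdot\prod_je^{(\vp_{a_j},\xi)\theta_j}\prod_a(\det\CV_a)^{-(\alpha_a,\xi)},\qquad
 \hchi_A=q^{\dim\fM/2}\,\chi_T(\fM,\CE).
\]
The two products together equal $\prod_a(\det\CC_a)^{(\vp_a,\xi)}$, so $\CE$ depends only on $\CC$. We define $F=F^{\lambda,\xi,\tau}$ by
\begin{equation}\label{eq:sol}
 f_A=\prod_jg_{a_j}^{1/2}\cdot\hchi_A\big|_{q=\eps}.
\end{equation}
Since $R\pi_*\CE$ is coherent, the denominator of $\hchi_A$ divides $\prod(1-\text{weight})$, the product being over the coordinates of $\BE$. The factors with $j=l$ are $1-q^k$ with $k\le h$, and they do not vanish at $q=\eps$. The other factors specialize to $D_A$. Thus \eqref{eq:sol} makes sense and satisfies (F1). Parts (a) and (b) of Lemma~\ref{lem:ext} are clear, since $\fM$ is a point when $w(A)=\lambda$.

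\subsection{The fibres of $\pi$}

The next lemma is known, cf.~\cite{Na,KS}. We include the proof to keep track of the tautological bundles.

\begin{Lem}\label{lem:fibre}
Let $U\in\BE$ be an $e\widetilde\Pi e$-module structure on $W$, fixed by a subtorus $T'$. Let $L=V^0\oplus W$ be the stable module generated by $W$ that induces $U$. Then $W'=W-C(q)V^0$ is an actual representation of $T'$. The fibre $\pi^{-1}(U)$ is $T'$-equivariantly isomorphic to the fibre over $0$ of the quiver variety with framing $W'$ and the same $\lambda$. Under this isomorphism, $\CV=V^0+\CV'$ and $\CC=\CC'$.
\end{Lem}

\begin{proof}
Let $\widehat U=\Hom_{e\widetilde\Pi e}(e\widetilde\Pi,U)$ be the coinduced module. The stable modules inducing $U$ are the submodules of $\widehat U$ that contain $L$. So the fibre is a Grassmannian of submodules of the $\Pi$-module $\widehat U/L$.

For a module $M$ and a node $a$, consider the complex $V_a\to W_a\oplus\bigoplus_{d\sim a}V_d\to V_a$. Its groups $H^0(M)$ and $H^1(M)$ are $\Hom$ and $\Ext^1$ from the simple module at $a$ to $M$. Both vanish for $\widehat U$, by adjunction. Also $H^0(L)=0$ by stability, and $H^2(L)=0$ because $W$ generates $L$. The long exact sequence gives $H^1(\widehat U/L)=0$ and $H^0(\widehat U/L)=H^1(L)$. The last group has class $W'_a$. Hence $\widehat U/L$ is the injective $\Pi$-module with socle $W'$. The same injective module arises from the zero module structure on $W'$, which proves the lemma.
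\end{proof}

For an object $E=\bigoplus_jX_{a_j,p_j}$, we write $[E]$ for the $I$-graded character with a term $q^{p_j}$ at the node $a_j$ for each $j$. We also write $E$ for the configuration $(a_j)$. We use the following case of the theory of Keller and Scherotzke.

\begin{Thm}[\cite{KS}, see also \cite{Fu}]\label{thm:KS}
Let $2\le k=p-r\le h$ and $W^0=[X_{a,p}\oplus X_{b,r}]$. The graded stable modules $L^0=V^0\oplus W^0$ generated by $W^0$ are parametrized by $u\in\Ext^1(X_{a,p},X_{b,r})$. The class $u$ records the action of the paths of length $k$ between the two framing vectors. If $X_{b,r}\to E\to X_{a,p}$ is the triangle with class $u$, then
\[
 W^0-C(q)V^0=[E].
\]
\end{Thm}

Every arrow shifts the degree by one, in the same direction. Hence the degrees occurring in $V^0$ lie strictly between $r$ and $p$. If $u\ne0$, all these degrees occur, and therefore
\begin{equation}\label{eq:drop}
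 \hgt E\le\hgt(\vp_a+\vp_b)-(k-1).
\end{equation}

\subsection{Residues}

Let $(X_{a,p},X_{b,r})$ be a fusing, or let $k=h$ and $a=\bar b$. In both cases $\Ext^1$ is a line, and we take $u=1$. The middle term $E$ is $X_{c,s}$ in the first case and $0$ in the second.

Let $\Xi^0$ be the character \eqref{eq:Xi} for $L^0$. Then $q\,\Xi^0$ is the cotangent space of a quiver variety at $L^0$. By \eqref{eq:Xi}, $\Xi^0$ is a sum of pairs $q^m+q^{-m}$ with $m$ odd and $1\le m\le k-1$. The graded stable modules with this dimension vector and with $u\ne0$ form a single punctured line, so the weight $1$ occurs exactly once in $q\,\Xi^0$. Thus
\begin{equation}\label{eq:K}
 \Xi^0=q+q^{-1}+\sum_{m\in\mathsf M}(q^m+q^{-m})
\end{equation}
for a multiset $\mathsf M$ of integers with $1<m\le h-1$. In particular,
\[
 K=\Big(2\sin\frac\pi h\prod_{m\in\mathsf M}\varphi_\eps(\eps^m)\Big)^{-1}
\]
is finite and positive.

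\begin{Prop}\label{prop:res}
Consider a configuration $(a,b,A)$. Let $y_1,y_2$ be the variables of $a,b$, let $x_l$ be those of $A$, and put $\psi=q^ky_2/y_1$. At $y_1=yq^p$, $y_2=yq^r$, we have
\begin{equation}\label{eq:res}
 (1-\psi)\,\hchi_{a,b,A}=\frac{q}{1-q^2}\prod_{m\in\mathsf M}\frac1{\varphi_q(q^m)}\cdot
 \prod_l\prod_{z\in V^0_{a_l}}\frac1{\varphi_q(yz/x_l)}\cdot\hchi_{E,A}.
\end{equation}
Here $z$ runs over the weights of $V^0_{a_l}$, and the variable of $E=X_{c,s}$ is $yq^s$.
\end{Prop}

\begin{proof}
Let $T'=\ker\psi$. Then $\BE^{T'}$ is a line, whose coordinate $u$ has weight $\psi$. The fixed locus $Y=\fM^{T'}$ is smooth and proper over this line. Let $\mathcal N$ be its normal bundle. The localization theorem gives
\[
 \chi_T(\fM,\CE)=\chi_T\big(Y,\ \CE/\textstyle\bigwedge_{-1}\mathcal N^*\big).
\]
Multiplication by $1-\psi$ replaces $Y$ by its derived fibre over $u=0$. After restriction to $T'$, the Euler characteristic of the derived fibre does not depend on $u$. So we may use the fibre $Y_1$ over $u=1$. It is smooth, since $T$ acts transitively on the set $u\ne0$.

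Let $\fM'=\fM(\lambda,(E,A))$. Its $T'$-fixed points all lie over $0$. By Lemma~\ref{lem:fibre} and Theorem~\ref{thm:KS}, we have $Y_1\cong(\fM')^{T'}$, with $\CC=\CC'$ and hence $\CE=\CE'$. The second expression in \eqref{eq:Xi} gives
\[
 \Xi=\Xi'+\Xi^0+\sum_l\sum_{z\in V^0_{a_l}}\big(yz/x_l+x_l/(yz)\big).
\]
The trivial weight in $q\,\Xi^0$ is the direction of $u$. Removing it and the cotangent bundle of $Y_1$ from $q\,\Xi$ leaves $\mathcal N^*$. Every remaining pair $z+z^{-1}$ in $\Xi-\Xi'$ contributes
\[
 \frac q{(1-qz)(1-q/z)}=\frac1{\varphi_q(z)},
\]
where the numerator comes from $q^{\dim\fM/2}$. The pair $q+q^{-1}$ contributes $q/(1-q^2)$. Localization on $\fM'$ turns the rest into $\hchi_{E,A}$.
\end{proof}

\begin{Lem}\label{lem:K}
For a fusing, $K\,G_{ab}(i\pi k/h)\,(g_ag_b/g_c)^{1/2}=\Gamma$. For $k=h$, we have $K\,G_{ab}(i\pi)\,g_a=1$.
\end{Lem}

\begin{proof}
For $I$-graded characters $Z,Z'$, put $\langle Z,Z'\rangle=\prod G_{dd'}\big(\eta+i\pi(m-m')/h\big)$. The product is over the terms $q^m$ of $Z_d$ and $q^{m'}$ of $Z'_{d'}$, and we extend it multiplicatively to virtual characters. Substitute $[E]=W^0-C(q)V^0$ and apply \eqref{eq:mesh} in each argument. This gives
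\[
 \frac{\langle W^0,W^0\rangle}{\langle[E],[E]\rangle}=\prod_{q^m\in\Xi^0}\varphi_\eps(e^\eta\eps^m).
\]
By \eqref{eq:K}, the modulus of the right side is asymptotic to $|\eta|^2/K^2$ as $\eta\to0$.

For a fusing, (G1) gives $|G_{ab}(\eta-i\pi k/h)|\sim|\eta|\,G_{ab}(i\pi k/h)/\Gamma^2$. So the modulus of the left side is asymptotic to $|\eta|^2g_ag_b\,G_{ab}(i\pi k/h)^2/(g_c\Gamma^2)$. For $k=h$ it is asymptotic to $|\eta|^2g_a^2\,G_{ab}(i\pi)^2$, because $S_{\bar bb}(i\pi)=-1$. The claims follow, since all the quantities in them are positive.
\end{proof}

\begin{Prop}\label{prop:sol}
The family \eqref{eq:sol} satisfies {\rm(F2)} and {\rm(F3)}.
\end{Prop}

\begin{proof}
At $q=\eps$, the constant in \eqref{eq:res} becomes $iK$. By \eqref{eq:mesh} and Theorem~\ref{thm:KS}, the factor of \eqref{eq:res} attached to $x_l$ becomes
\begin{equation}\label{eq:spect}
 \frac{G_{ca_l}(\vartheta_c-\theta_l)}{G_{aa_l}(\vartheta_a-\theta_l)\,G_{ba_l}(\vartheta_b-\theta_l)},
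\end{equation}
where $\vartheta_a,\vartheta_b,\vartheta_c$ are the rapidities of $a,b,c$. The numerator is absent if $E=0$.

Let $k<h$. At $q=\eps$, no other factor of the denominator of $\hchi_{a,b,A}$ vanishes identically on $\psi=1$. So \eqref{eq:res} specializes to the residue of $f_{a,b,A}$. Now \eqref{eq:spect} and Lemma~\ref{lem:K} give (F3).

For the configuration $(\bar a,a,A)$, there are two simple poles $y_1=q^{\pm h}y_2$, which merge at $q=\eps$. Both residues are given by \eqref{eq:res}, with the first two particles interchanged for the sign $-$. In particular, they are regular at $q=\eps$. By partial fractions, the limit has at most a simple pole, whose residue is the sum of the two limits. By \eqref{eq:spect} and Lemma~\ref{lem:K}, the first one contributes $iF_A$ to the residue in (F2).

The second one is computed at $\theta'=\theta-i\pi$, and it has the opposite sign because the two variables are interchanged. Passing to $\theta'=\theta+i\pi$ multiplies the exponential prefactor by $\gamma_{\bar a}$. The minimal form factors leave, for each $l$, the ratio
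\[
 \frac{G_{\bar aa_l}(\theta-\theta_l+i\pi)}{G_{\bar aa_l}(\theta-\theta_l-i\pi)}=S_{\bar aa_l}(i\pi-\theta+\theta_l)=S_{aa_l}(\theta-\theta_l).
\]
So the second contribution is $-i\gamma_{\bar a}\prod_lS_{aa_l}(\theta-\theta_l)\,F_A$, as required.
\end{proof}

\subsection{Growth}

\begin{proof}[Proof of Lemma~\ref{lem:ext}]
Only (c) remains. The scalars in $T$ act trivially on $\fM$ and act on $\CE$ with weight $(\lambda,\xi)+\deg\tau$. This gives the spin.

Write $A=(a,A')$, and consider the subgroup of $T$ that scales $x_1$. Its fixed locus is the union of the products $\fM(\mu,(a))\times\fM(\lambda-\mu,A')$, where $\mu$ is a weight of $R(\vp_a)$. By \eqref{eq:Xi}, the normal bundle has the weights $x_1$ and $x_1^{-1}$ with equal multiplicities. Comparing dimensions, this multiplicity is
\[
 d=(\vp_a,w(A'))-(\mu,\lambda-\mu).
\]
Hence $1/\bigwedge_{-1}$ of the conormal bundle has order $d$ at $x_1=0$. The class $\CE$ has order at least $(\mu,\xi)$, because $\tau$ involves only positive power sums. So the order of $\hchi_A$ is at least the minimum over $\mu$ of
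\[
 d+(\mu,\lambda-\nu)=(\vp_a,w(A'))+(\mu,\mu-\nu).
\]
This says that the numerator of $\hchi_A$ is divisible by a power of $x_1$, so it persists at $q=\eps$. Thus $F_A$ has order at least $\kappa_a(\nu)$ in $\theta_1$.
\end{proof}

\begin{Rk}
For $\fg=A_1$, $\lambda=\vp$, $\xi=0$ and $\tau=1$, three particles correspond to $\fM=T^*\mathbb P^2$. Formula \eqref{eq:sol} then gives $i\prod_{j<l}\tanh\frac12(\theta_j-\theta_l)$, the form factor of the Ising spin.
\end{Rk}

\section{High order poles}\label{sec:poles}

Here we show that (F2) and (F3) control all the poles allowed by (F1).

\begin{Prop}\label{prop:pole}
Let $F$ be a solution, let $A$ be a configuration, and let $2\le k=p-r\le h$. Suppose that $F_{E,A}=0$ for the middle term $E$ of every non-split triangle $X_{b,r}\to E\to X_{a,p}$. Then $f_{a,b,A}$ has no pole along $y_1=\eps^ky_2$.
\end{Prop}

\begin{proof}
For $k=h$, this follows from (F2). Let $k<h$. Then both objects lie in the category of representations of a bipartite quiver, formed by the $X_{d,m}$ with $r\le m<r+h$. We denote its Euler form by $\langle\cdot,\cdot\rangle$. Fix generic values of the rapidities of $A$ and of a parameter $\theta$.

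\medskip\noindent
\underline{Step 1}: all the local data come from one symmetric function.

For a representation $M=\bigoplus_jX_j$ with $X_j=X_{a_j,p_j}$, give the $j$-th particle the rapidity $\theta+i\pi p_j/h+\delta_j$. The numerator $N_{M,A}$ becomes a holomorphic germ $\mathsf n_M(\delta)$ at $\delta=0$. We write $\doteq$ for equality up to an invertible germ. We claim that
\begin{equation}\label{eq:euler}
 F_{M,A}\doteq\mathsf n_M\prod_{j<l}(\delta_j-\delta_l)^{\langle X_j,X_l\rangle}.
\end{equation}
To see this, put $m=|p_j-p_l|$ and $\tc=\tc_{a_ja_l}$. The denominator vanishes along $\delta_j=\delta_l$ to order $\tc(m-1)$. By (G1) and (G2), the minimal form factor vanishes to order $0$ if $p_j>p_l$, and to order $\tc(m-1)+\tc(m+1)$ if $p_j\le p_l$. The difference is $\langle X_j,X_l\rangle$ by \eqref{eq:homext}.

Suppose that $(X_1,X_2)$ is a fusing, and let $M'$ be obtained from $M$ by replacing $X_1\oplus X_2$ with the middle term. We have $\langle X_1,X_2\rangle=-1$, and the Euler form is additive. So (F3) and \eqref{eq:euler} give $\mathsf n_M|_{\delta_1=\delta_2}\doteq\mathsf n_{M'}$. By the symmetry of the numerators, the same holds for a fusing in any two positions.

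By Schofield's induction \cite{Ri}, every non-simple indecomposable representation of a Dynkin quiver is the middle term of a fusing of two representations. Let $\mathsf n$ be the germ of the semisimple representation with a given dimension vector. It is symmetric in the variables attached to isomorphic simple summands. For every $M$ with that dimension vector, we obtain
\begin{equation}\label{eq:spec}
 \mathsf n_M\doteq\mathrm{sp}_M(\mathsf n).
\end{equation}
Here the specialization $\mathrm{sp}_M$ sets all the variables of the composition factors of $X_j$ equal to $\delta_j$.

\medskip\noindent
\underline{Step 2}: divisibility.

Let $\mathsf G$ be the base change group acting on the space $\mathrm{Rep}$ of representations with this dimension vector. Each homogeneous component of $\mathsf n$ is a class in $H^*_{\mathsf G}(\mathrm{Rep})$, and $\mathrm{sp}_M$ is its restriction to the orbit $\mathcal O_M$, see \cite{FR}. The normal space to $\mathcal O_M$ is $\Ext^1(M,M)$. Its Euler class is
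\[
 e_M=\pm\prod_{j\ne l}(\delta_j-\delta_l)^{\dim\Ext^1(X_j,X_l)},
\]
which is not a zero divisor. So the Gysin sequences of the orbit stratification split into short exact sequences \cite{AB}. In particular, a class on an open union of orbits vanishes if it vanishes on each of them.

Take $M=X_{a,p}\oplus X_{b,r}$, and let $\mathcal U$ be the open union of the orbits whose closures contain $\mathcal O_M$. Each of them meets the transversal slice $\Ext^1(M,M)=\Ext^1(X_{a,p},X_{b,r})$. So each orbit in $\mathcal U\setminus\mathcal O_M$ is that of a middle term $E$ of a non-split extension. By the hypothesis and \eqref{eq:spec}, we have $\mathrm{sp}_E(\mathsf n)=0$.

Thus every component of $\mathsf n$ vanishes on $\mathcal U\setminus\mathcal O_M$. Its restriction to $\mathcal U$ is then a pushforward from $\mathcal O_M$. Hence $\mathrm{sp}_M(\mathsf n)$ is divisible by $e_M=\pm(\delta_1-\delta_2)^{\tc_{ab}(k-1)}$. By \eqref{eq:spec}, so is $\mathsf n_M$, and this cancels the pole.
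\end{proof}

Every factor of $D_A$ is of the form treated in Proposition~\ref{prop:pole}, after a reordering of $A$. By \eqref{eq:drop}, the middle terms have smaller height. This proves Lemma~\ref{lem:lead}.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
By Lemma~\ref{lem:ext}(a,b), the sum is finite on each configuration and the map is injective. Given a nonzero solution, consider the least height at which it is nonzero. By Lemma~\ref{lem:lead}, its components of that height are as in Lemma~\ref{lem:ext}(b), for some $\tau_\lambda\in\Lambda_\lambda$. Subtracting the corresponding $F^{\lambda,\xi,\tau_\lambda}$ raises the least height, and we continue inductively.
\end{proof}

\section{Counting the solutions}\label{sec:count}

We now prove the first equality in \eqref{eq:count}. For stable $\nu$, the growth conditions are already sharp on the components of least height. For $\nu=0$, they are sharp only for the minuscule particles, and we must first show that the other particles decay faster than required.

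\subsection{Forced zeros of chiral solutions}

\begin{Prop}\label{prop:zero}
Let $\fg\ne E_8$ and $F\in\CF^\sigma_0[\ell]$. Let $c\in I$, and let $A$ be a configuration with $\vp_c+w(A)\in\sigma$. Suppose that $F_{B,A}=0$ for all $B$ with $\hgt B<\hgt\vp_c$. Then $F_{c,A}$ has order at least $|\vp_c|^2$ in the rapidity of $c$.
\end{Prop}

\begin{proof}
If $\vp_c$ is minuscule, then $\kappa_c(0)=|\vp_c|^2$ and there is nothing to prove. This settles type $A_n$. We treat the other nodes in the order in which they appear in the following list of fusings, cf.~\cite{BCDS}. In each case $a$ is minuscule, and $b$ is either minuscule or has already been treated.
\[
\begin{array}{c|l|c}
 \fg & (a,b)\to c & m\\ \hline
 D_n & (n,n)\to c\ \text{ or }\ (n,n-1)\to c,\quad 2\le c\le n-2 & \lfloor(n-c)/2\rfloor\\
 E_6 & (1,1)\to3,\ \ (6,6)\to5,\ \ (1,6)\to2,\ \ (1,3)\to4 & 1\\
 E_7 & (7,7)\to1 & 2\\
 E_7 & (7,7)\to6,\ \ (7,1)\to2,\ \ (7,2)\to3,\ \ (7,6)\to5,\ \ (7,5)\to4 & 1
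\end{array}
\]
In type $D_n$, the first option is taken when $n-c$ is even. Each entry has three properties:
\begin{itemize}
\item[(i)] $|\vp_c|^2=|\vp_a+\vp_b|^2-2m$.
\item[(ii)] There are $m$ gaps $k<h$ with $\tc_{ab}(k-1)=1$, including that of the fusing, such that at every other gap all non-split middle terms have height less than $\hgt\vp_c$. This holds for both orders of the pair $(a,b)$.
\item[(iii)] If $\lambda\in P^+\cap(\vp_b+Q)$ and $\hgt\lambda<\hgt\vp_b$, then $\hgt\lambda+\hgt\vp_a<\hgt\vp_c$.
\end{itemize}

\medskip\noindent
\underline{Step 1}: verification of (i)--(iii).

In type $D_n$, the gaps with nonzero $\Ext^1$ are $k=2(n-1-c')$, where $0\le c'\le n-2$ and $c'\equiv c\pmod 2$. The middle term is the particle $c'$, or zero if $c'=0$. For the pair $(7,7)$ in $E_7$, the gaps are $2,10,18$, and the middle terms are $6$, $1$ and zero. All these $\Ext^1$ groups are lines, so (ii) follows in these cases. Property (i) follows from $|\vp_c|^2=c$ in $D_n$, and from $|\vp_7|^2=3/2$ and $|\vp_1|^2=2$ in $E_7$.

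In the other entries, $\vp_a+\vp_b-\vp_c$ is the sum of the simple roots on the path from $a$ to $b$, which gives (i). Let the path have $d$ nodes. The least gap with nonzero $\Ext^1$ is $d+1$. There, $V^0$ has one vector at each node of the path, so the middle term is the particle $c$. It is indecomposable, so the corresponding two roots have inner product $-1$, and the pair is a fusing by \eqref{eq:homext}. For larger gaps, \eqref{eq:drop} gives (ii).

Property (iii) is vacuous for minuscule $b$. The heights of the fundamental weights are
\[
 E_6\colon\ (8,11,15,21,15,8),\qquad E_7\colon\ \big(17,\tfrac{49}2,33,48,\tfrac{75}2,26,\tfrac{27}2\big).
\]
For $b=3$ in $E_6$, the largest possible $\hgt\lambda$ is $8$. For $b=1,2,6,5$ in $E_7$, it is $0,\frac{27}2,17,\frac{61}2$ respectively. In each case (iii) holds.

\medskip\noindent
\underline{Step 2}: the order of $F_{c,A}$.

The function $F_{a,b,A}$ has order at least $|\vp_a|^2$ in the rapidity of $a$. By (iii) and the hypothesis, we have $F_{B,a,A}=0$ whenever $\hgt B<\hgt\vp_b$; if $w(B)\notin\vp_b+Q$, this vanishing is due to the charge. So the proposition for $b$, applied with $(a,A)$ in place of $A$, shows that $F_{a,b,A}$ has order at least $|\vp_b|^2$ in the rapidity of $b$.

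By (ii) and Proposition~\ref{prop:pole}, the poles of $f_{a,b,A}$ in $y_1/y_2$ are at most simple and lie on $2m$ lines $y_1=\eps^{\pm k}y_2$. Let $\Delta(y_1,y_2)$ be the product of the corresponding linear forms. For generic rapidities of $A$, we can therefore write
\[
 f_{a,b,A}=y_1^{(\vp_a,\,\vp_a+\vp_b+w(A))}\ y_2^{(\vp_b,\,\vp_a+\vp_b+w(A))}\ \frac{H(y_1,y_2)}{\Delta(y_1,y_2)},
\]
with $H$ holomorphic at the origin. Take the residue in (F3) and let $y_1,y_2\to0$ along the line of the fusing. By (G3), the minimal form factors involving $A$ cancel the terms with $w(A)$ in the exponents. Hence $F_{c,A}$ has order at least $|\vp_a+\vp_b|^2-2m$, which equals $|\vp_c|^2$ by (i).
\end{proof}

\subsection{Proof of the first equality in \eqref{eq:count}}

Let $F\in\CF^\sigma_\nu[\ell]$ be nonzero. Let $A$ have the least height among the configurations with $F_A\ne0$, and put $\lambda=w(A)$. By Lemma~\ref{lem:lead},
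\[
 f_A=\tau(x)\prod_jg_{a_j}^{1/2}e^{(\vp_{a_j},\lambda-\nu)\theta_j}
\]
for some $\tau\in\Lambda_\lambda$, homogeneous of degree $\ell-(\lambda,\lambda-\nu)$.

The function $F_A$ has order at least $(\vp_{a_j},\vp_{a_j}-\nu)$ in each $\theta_j$. For stable $\nu$ this is the definition of $\CF^\sigma_\nu[\ell]$, and for $\nu=0$ it is Proposition~\ref{prop:zero}. By (G3), these bounds say exactly that $\tau$ is a polynomial. So $F^{\lambda,\lambda-\nu,\tau}$ lies in $\CF^\sigma_\nu[\ell]$ by Lemma~\ref{lem:ext}(c), and we may subtract it from $F$.

Only finitely many $\lambda$ satisfy $(\lambda,\lambda-\nu)\le\ell$, so this process terminates. By Lemma~\ref{lem:ext}(a,b), the solutions so obtained are linearly independent for different $\lambda$ and for independent $\tau$. Thus $\CF^\sigma_\nu[\ell]$ is isomorphic to the direct sum, over $\lambda\in P^+\cap\sigma$, of the spaces of polynomials in $\Lambda_\lambda$ of degree $\ell-(\lambda,\lambda-\nu)$. This is the first equality in \eqref{eq:count}. \qed

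\medskip
Together with Proposition~\ref{prop:char} below, this proves Theorem~\ref{thm:count}.

\appendix
\section{The character identity}\label{sec:app}

This appendix compares the fermionic sums with the coset characters. The method is that of Cherednik and Feigin \cite{CF}, who obtained in this way the sums with $\nu=0$.

\subsection{Finitized characters}

Let $\mu$ be a dominant weight of level two. Let $\mu'$ run over the dominant weights in the orbit of $\mu$ under the dot action of the affine Weyl group at level two. We write $\sgn(\mu')$ for the sign of the corresponding group element, and put $\delta(\mu')=(\mu',\mu'+2\rho)/(2h+4)$. For a graded $\fg$-module $M$, define
\[
 b_\mu(M)=\sum_{\mu'}\sgn(\mu')\,t^{-\delta(\mu')}\,[M:R(\mu')]_t .
\]
Multiply the Weyl--Kac formula for $\Theta_0$ by $\Theta_\sigma$, which is invariant under the affine Weyl group. Comparing coefficients shows that $b_\mu(M)=b^{0,\sigma}_\mu$ when $M$ is the level one module with character $\Theta_\sigma$.

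For $\nu\in P^+\cap\sigma$, let $\mathrm{Dem}(\nu)$ be the $\fg$-stable Demazure submodule of this module with extremal weight $\nu$. We set
\begin{equation}\label{eq:fin}
 b^{[\nu]}_\mu(t)=b_\mu(\mathrm{Dem}(\nu)).
\end{equation}
The Demazure modules exhaust the level one module. The term of $\mu'$ in $b_\mu$ has order at least $|\mu'|^2/2-\delta(\mu')$ in $t$, and this tends to infinity with $\mu'$. Hence $b^{[\nu]}_\mu\to b^{0,\nu}_\mu$ coefficientwise as $\nu\to\infty$. Also $b^{[0]}_\mu=\delta_{\mu0}$.

\subsection{The identity}

Let $P_\lambda(X;t)$ be the $q$-Whittaker ($q$-Hermite) polynomials with parameter $t$. By \cite{Ion},
\begin{equation}\label{eq:ion}
 \ch\mathrm{Dem}(\nu)=t^{|\nu|^2/2}P_\nu(X;t^{-1}).
\end{equation}
Let $\mathsf W$ be the Weyl group, and consider the constant term pairing
\[
 \langle f,g\rangle=\frac{(t;t)_\infty^{|I|}}{|\mathsf W|}\ \mathrm{CT}\Big(f(X)\,g(X^{-1})\prod_{\alpha}(X^\alpha;t)_\infty\Big),
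\]
the product being over all roots. The norm formula and the Gaussian integral formula of \cite{Ch,CF} read
\begin{equation}\label{eq:cher}
 \langle P_\lambda,P_{\lambda'}\rangle=\delta_{\lambda\lambda'}\,(t)_\lambda,\qquad
 \langle\Theta_{\lambda-\nu}P_\nu,P_\lambda\rangle=t^{|\lambda-\nu|^2/2}.
\end{equation}

\begin{Prop}\label{prop:char}
The second equality in \eqref{eq:count} holds for all $\nu\in P^+$ and $\sigma\in P/Q$.
\end{Prop}

\begin{proof}
Expand $\Theta_\sigma$ and $\Theta_{\sigma-\nu}P_\nu$ in the orthogonal basis $P_\lambda$, using \eqref{eq:cher}. This gives
\[
 \langle\Theta_\sigma,\Theta_{\sigma-\nu}P_\nu\rangle
 =\sum_{\lambda\in P^+\cap\sigma}\frac{t^{|\lambda|^2/2+|\lambda-\nu|^2/2}}{(t)_\lambda}
 =t^{|\nu|^2/2}\sum_{\lambda\in P^+\cap\sigma}\frac{t^{(\lambda,\lambda-\nu)}}{(t)_\lambda}.
\]
Since $\Theta_{\sigma-\nu}(X^{-1})=\Theta_{\nu-\sigma}(X)$, the left side also equals
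\[
 \langle\Theta_\sigma\Theta_{\nu-\sigma},P_\nu\rangle=\sum_\mu b^{\sigma,\nu-\sigma}_\mu(t)\,\langle\Theta^{(2)}_\mu,P_\nu\rangle .
\]
By the Weyl--Kac formula and \eqref{eq:ion}, we have
\[
 \langle\Theta^{(2)}_\mu,P_\nu\rangle=\sum_{\mu'}\sgn(\mu')\,t^{\delta(\mu')}\,[P_\nu:R(\mu')]_t=t^{|\nu|^2/2}\,b^{[\nu]}_\mu(t^{-1}).
\]
Comparing the two expressions proves the identity.
\end{proof}

\end{document}
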